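\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{OQ}{Open Question}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\PP{\mathbb P}
\def\vt{\vartheta}
\allowdisplaybreaks

\title[Anomalous dissipation with a fixed force]{Onsager critical anomalous dissipation\\ with a viscosity-independent force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct one smooth initial datum and one body force for which the Leray solutions of the $3d$ Navier--Stokes equations dissipate almost all of the initial energy at every viscosity $\nu>0$, and are bounded in $L^3_tC_x^{1/3-}$ uniformly in $\nu$. We also show that, for a suitable fixed continuous force, the vanishing viscosity limit does not select a solution of the Euler equations. This answers the two open questions of Bru\`e, Colombo, Crippa, De Lellis and Sorella \cite{BCCDS}.
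\end{abstract}

\maketitle

\section{Introduction}

Let $\T^d=(\R/2\pi\Z)^d$ carry the normalized Lebesgue measure, and write $\|\cdot\|_p$ for the norm of $L^p(\T^d)$. On $[0,T]\times\T^3$ we consider the Cauchy problem
\begin{equation}\tag{NS}\label{NS}
\partial_tv_\nu+v_\nu\cdot\nabla v_\nu+\nabla P_\nu=\nu\Delta v_\nu+F,\qquad \diver v_\nu=0,\qquad v_\nu(0)=v_{\rm in},
\end{equation}
and its inviscid counterpart
\begin{equation}\tag{E}\label{E}
\partial_tv_0+v_0\cdot\nabla v_0+\nabla P_0=F,\qquad \diver v_0=0,\qquad v_0(0)=v_{\rm in}.
\end{equation}
A Leray solution of \eqref{NS} is a weak solution in $L^2_tH^1_x$, weakly continuous in $L^2$, which satisfies the energy inequality from time $0$. A family of such solutions has \emph{anomalous dissipation} if
\begin{equation}\label{AD}
\limsup_{\nu\downarrow0}\ \nu\int_0^T\|\nabla v_\nu\|_2^2\,dt>0 .
\end{equation}

Bru\`e and De Lellis \cite{BDL} obtained \eqref{AD} by letting the force $F=F_\nu$ depend on the viscosity, subject to uniform H\"older bounds. The main theorem of \cite{BCCDS} adds an almost Onsager critical estimate: given $\alpha<1/3$, there is an example with $v_\nu$ bounded in $L^3_tC^\alpha_x\cap L^\infty_{t,x}$ and $F_\nu$ bounded in $L^{1+\sigma}_tC^\sigma_x$ for some $\sigma>0$. Later, Cheskidov \cite{Ch} produced total dissipation along a sequence of viscosities, and Cheskidov and Peng \cite{CP} did so with a limit in borderline Besov classes. Johansson and Sorella \cite{JS} used time-independent forces, with $\nu$-dependent initial data. See \cite{Li} for a further recent construction.

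In all these works the force is adjusted to the viscosity. Whether this can be avoided is asked in \cite[Section 2]{BDL}. Open Question 1 of \cite{BCCDS} asks for the main theorem of that paper with a single force in $L^1_tL^\infty_x$. To our knowledge the problem was open even for a force in $L^1_tL^2_x$ and with no H\"older bound on the solutions. We prove the following.

\begin{maintheorem}[Anomalous dissipation with a fixed force]\label{A}
Let $T=1$, $\gamma\in[0,1]$ and $\varepsilon>0$. There are a datum $v_{\rm in}=(0,0,\sin\lambda x_2)$, with $\lambda$ a positive integer, and a divergence-free, mean-zero force $F\in C^\infty([0,1)\times\T^3;\R^3)$ with the following properties. For every $\nu>0$ problem \eqref{NS} has a unique Leray solution $v_\nu$, which is smooth for $t<1$. Moreover:
\begin{itemize}
\item[(i)] $\|F\|_{L^1((0,1);L^\infty)}\le\varepsilon$, and $F\in L^r((0,1);C^\sigma)$ whenever $1\le r\le\infty$ and $0<\sigma<1-2\gamma+\gamma/r$. If $\gamma=0$, then $F\in C^\sigma([0,1]\times\T^3)$ for every $\sigma<1$.
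\item[(ii)] For \emph{every} $\nu>0$,
\[
2\nu\int_0^1\|\nabla v_\nu\|_2^2\,dt\ge(1-\varepsilon)\|v_{\rm in}\|_2^2 .
\]
\item[(iii)] $\sup_{\nu>0}\|v_\nu\|_{L^\infty((0,1)\times\T^3)}<\infty$, and
\[
\sup_{\nu>0}\|v_\nu\|_{L^r((0,1);C^\alpha)}<\infty\qquad\text{whenever } 1\le r<\infty,\quad 0<\alpha r<\gamma .
\]
\item[(iv)] As $\nu\to0$, $v_\nu$ converges in $L^2((0,1)\times\T^3)$ to a solution $v_0$ of \eqref{E}.
\end{itemize}
\end{maintheorem}

Given $\alpha<1/3$, any $\gamma\in(3\alpha,1)$ yields the bounds of \cite[Theorem A]{BCCDS} with a single force in $L^{1+\sigma}_tC^\sigma_x$, and with an infimum over all viscosities in place of the upper limit. For $\gamma=1$ the force lies in $L^1_tL^\infty_x$, and the same family is bounded in $L^3_tC^\alpha_x$ for \emph{all} $\alpha<1/3$. For $\gamma=0$ we obtain a single force in $\bigcap_{\sigma<1}C^\sigma$, as requested in \cite{BDL}.

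\begin{remark}\label{r:end}
The range $\alpha<1/3$ is optimal for examples whose only singular time is $t=1$. Indeed, let $F\in L^1_tL^2_x$, and let Leray solutions $v_\nu$ converge in $L^2$, locally uniformly in $t\in[0,1)$, to a solution $v_0$ of \eqref{E} that is smooth for $t<1$. A uniform bound in $L^3_tC^{1/3}_x$ passes to $v_0$. By the commutator estimate of \cite{CET}, the energy flux of the mollification of $v_0$ is at most $C\|v_0(t)\|^3_{C^{1/3}}$. For each $t<1$ this flux tends to zero with the mollification scale. By dominated convergence $v_0$, extended by weak continuity, satisfies the energy balance on $[0,1]$. Since $v_\nu(1)\rightharpoonup v_0(1)$, the energy inequality then excludes \eqref{AD}.
\end{remark}

Our force is not smooth at $t=1$, and we do not obtain $\varepsilon=0$ in (ii). We also leave the following question open.

\begin{OQ}
Can \eqref{AD} hold for a fixed force in $L^1_tL^\infty_x$ together with a uniform bound in $L^\infty_tC_x^{1/3-}$, or in $L^3_tC_x^{1/3}$?
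\end{OQ}

\subsection{Lack of selection}
A solution of \eqref{E} is \emph{admissible} if
\begin{equation}\label{adm}
\|v_0(t)\|_2^2\le\|v_{\rm in}\|_2^2+2\int_0^t\!\!\int_{\T^3}F\cdot v_0\qquad\text{for a.e. }t .
\end{equation}
Distinct admissible vanishing viscosity limits were found in \cite{BCCDS} using $\nu$-dependent forces. In \cite{ACM} non-unique limits are produced with a fixed force and $\nu$-dependent data. Open Question 2 of \cite{BCCDS} asks for an example in which both are fixed.

\begin{maintheorem}[Lack of selection with a fixed force]\label{B}
Let $T=2$ and $v_{\rm in}=(0,0,\sin x_1)$. There is a continuous divergence-free force $F$ on $[0,2]\times\T^3$, smooth for $t\neq1$, such that \eqref{NS} has a unique Leray solution $v_\nu$ for every $\nu>0$ and the following holds. Along two sequences $\nu\to0$, $v_\nu$ converges weakly$^*$ in $L^\infty$ to two admissible solutions $v_0^{\rm cs}$ and $v_0^{\rm ds}$ of \eqref{E}. The first satisfies \eqref{adm} with equality, whereas
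\[
\|v^{\rm ds}_0(t)\|_2^2<\frac12\|v_{\rm in}\|_2^2+2\int_0^t\!\!\int_{\T^3}F\cdot v^{\rm ds}_0\qquad\text{for a.e. }t\in(1,2).
\]
\end{maintheorem}

In Theorem \ref{B} a uniform $L^\infty$ bound is claimed only along the two sequences.

\section{Strategy of the proof}

As in \cite{JY,BDL,BCCDS}, nothing depends on $x_3$. We write $v_\nu=(u_\nu,\vt_\nu)$, $F=(f,0)$ and $v_{\rm in}=(0,\vt_{\rm in})$, so that \eqref{NS} becomes the following system on $\T^2$:
\begin{align}
\partial_tu_\nu+u_\nu\cdot\nabla u_\nu+\nabla P_\nu&=\nu\Delta u_\nu+f,\qquad \diver u_\nu=0,\qquad u_\nu(0)=0,\label{2d}\\
\partial_t\vt_\nu+u_\nu\cdot\nabla\vt_\nu&=\nu\Delta\vt_\nu,\qquad \vt_\nu(0)=\vt_{\rm in}.\label{ad}
\end{align}
We take $f=\partial_tu$, where $u(t)$ is a shear flow for each $t$. The use of sawtooth shears and invariant cones comes from \cite{DEIJ,EL}, and the use of pauses in which diffusion acts comes from \cite{CCS}.

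The new difficulty is that $u_\nu$ is no longer prescribed. We must control $w=u_\nu-u$ until the scalar reaches the diffusive scale. This requires that perturbations of the velocity grow hardly faster than the gradient of the scalar. However, a periodic shear of total strain $b$ stretches the scalar by a factor $b$, while the Kelvin--Helmholtz instability may amplify $w$ by $e^{cb}$.

We avoid this loss by a conjugation. Stage $q$ consists of a shear $G_q$ of strain $q$ and long wavelength, a transversal shear $H_q$ of strain $1$ and much shorter wavelength, and finally $-G_q$. It stretches the scalar by $q^2$. The linearized Euler evolution along $-G_q$ is exactly the inverse of that along $G_q$, and $H_q$ barely changes the long waves on which $G_q$ is unstable. The exponential growth therefore cancels (Proposition \ref{p:lin}).

In Section \ref{s:NS} we deduce nonlinear stability up to a stage $N(\nu)$, and show that during the pauses the transported scalar is almost an eigenfunction of the Laplacian. This yields the dissipation. After stage $N(\nu)$ we no longer compare $u_\nu$ with $u$. We bound it by combining a vorticity estimate with a uniformly local energy estimate, an idea due to Zelik \cite{Z}.

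\subsection*{Notation and standard facts}
We write $\nabla^\perp=(-\partial_2,\partial_1)$ and $\curl=\nabla^\perp\cdot$, and denote the Leray projector by $\PP$. We use three classical facts.
\begin{itemize}
\item The system \eqref{2d}--\eqref{ad} with smooth $\vt_{\rm in}$ has a smooth solution as long as $f$ is smooth. If $f$ is only bounded, then $u_\nu$ is bounded in $L^\infty_tC^{1/2}_x$ in terms of $\nu$, $T$ and $\|f\|_{L^\infty}$. In both cases $|\vt_\nu|\le\|\vt_{\rm in}\|_\infty$.
\item A bounded Leray solution with force in $L^1_tL^2_x$ is the only Leray solution with that force and datum \cite{Se}.
\item The norm of $\nabla^2\Delta^{-1}$ on $L^p(\T^2)$ is at most $Cp$ for $2\le p<\infty$ (\cite[Chapter II]{St} and transference).
\end{itemize}
The letter $C$ denotes absolute constants, which may change from line to line. In particular they do not depend on $\nu$, $p$, $q$, or the integer $m$ below.

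\section{Construction and linear stability of the $2d$ velocity field}

\subsection{Choice of the parameters}
The stages are indexed by $q\ge m$, where $m$ is a large integer depending only on $\varepsilon$. Set
\[
\lambda_q=((q-1)!)^2,\qquad E_q=e^{q(\log q)^{1/2}},\qquad L_q=e^{q(\log q)^{2/3}},\qquad D_q=e^{q(\log q)^{3/4}},
\]
so that $\lambda_{q+1}=q^2\lambda_q$. For each fixed $K\geq1$ and all large $q$,
\begin{equation}\label{hier}
\begin{gathered}
q^K+K^q\le E_q,\qquad E_q^K\le L_q,\qquad L_q^K\le D_q,\qquad D_q^K\le\lambda_q,\\
2\le L_{q+1}/L_q,\qquad (L_{q+1}/L_q)^K\le D_{q+1}/D_q\le q .
\end{gathered}
\end{equation}
We take $m$ so large that \eqref{hier} holds for $q\ge m$ with a sufficiently large absolute $K$, and we use it without further mention. Define
\[
\kappa_q=\lceil\lambda_qL_q^{-4}\rceil,\quad \mu_q=\lambda_qL_q^{-5},\quad \ell_q=\lceil\lambda_qL_q^{-6}\rceil,\qquad T_q=\lambda_q^{-\gamma}D_q^{2\gamma-1},\quad \tau_q=T_qL_q^{-2}.
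\]
Since $T_q=(D_q/\lambda_q)^\gamma(1/D_q)^{1-\gamma}$, we have
\begin{equation}\label{T}
\frac{D_q}{\lambda_q}\le T_q\le\frac1{D_q},\qquad \frac{D_{q+1}}{q^2D_q}\le\frac{T_{q+1}}{T_q}\le\frac12 .
\end{equation}
Hence, for $0\le k\le100$, the sequence $\lambda_qL_q^{-k}$ increases, while $L_q^k/(\lambda_qT_q)$ is at most $L_q^{-1}$ and drops by a factor of at least $2$ at each step. We abbreviate
\[
U_q=L_q^9/(\lambda_qT_q).
\]

\subsection{Construction of the velocity field}
Let $s_q$ be the mollification at scale $q^{-2}$ of the periodic function equal to $|y|-\pi/2$ on $[-\pi,\pi]$. It has mean zero, $|s_q|\le2$, $|s_q'|\le1$, and $|s_q^{(n)}|\le Cq^{2(n-1)}$ for $2\le n\le4$. Also $|s_q'|=1$ outside a set of measure at most $q^{-2}$. If $q-m$ is even, let
\[
G_q(x)=(0,g_q(x_1)),\quad g_q(y)=\frac{q}{\ell_q}s_q(\ell_qy),\qquad H_q(x)=(h_q(x_2),0),\quad h_q(y)=\frac1{\kappa_q}s_q(\kappa_qy).
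\]
If $q-m$ is odd, exchange the roles of the two coordinates. Computations within one stage will be written for the even case.

Fix $0\le\chi\in C_c^\infty((0,1))$ with integral one. The \emph{pulse} with profile $V$ on $[s,s+\tau]$ is the field $\tau^{-1}\chi((t-s)/\tau)V(x)$. Set
\[
t_q=1-\sum_{j\ge q}(T_j+3\tau_j)>0,\qquad I_q=[t_q,t_{q+1}],\qquad I_q^0=[t_q,t_q+T_q].
\]
Then $|I_q|\le2T_q$ and $1-t_q\le4T_q$. Let $u=0$ on $[0,t_m]$ and on each \emph{pause} $I_q^0$. On the rest of $I_q$, let $u$ consist of three consecutive pulses of length $\tau_q$, with profiles $G_q$, $H_q$, $-G_q$. Finally, set
\[
f=\partial_tu,\qquad \Omega=\curl u,\qquad \vt_{\rm in}=\sin(\lambda_mx_2).
\]
The field $u$ is smooth for $t<1$, divergence-free and mean-zero, and $u\cdot\nabla u=0$. The definitions give
\begin{gather}
\int_{I_q}\|\nabla u\|_\infty\le3q,\qquad \int_{I_q}\|\nabla^nu\|_\infty\le q^C\kappa_q^{n-1}\quad(2\le n\le4),\label{ub}\\
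\int_{I_q}\|f\|_\infty\le\frac{Cq}{\ell_q\tau_q}\le U_q,\qquad \int_0^{t_{q+1}}\|\nabla f\|_\infty\le\frac{Cq}{\tau_q}\le\lambda_q .\label{fb}
\end{gather}

\subsection{The linearized Euler equations}
Let $S(t,s)$ be the solution operator of
\begin{equation}\label{lin}
\partial_tw+\PP\diver(u\otimes w+w\otimes u)=0
\end{equation}
on smooth, mean-zero, divergence-free fields. For such a field we write $w=\nabla^\perp\psi$ with $\int\psi=0$, and $\zeta=\curl w=\Delta\psi$. For $2\le p<\infty$ put
\[
\|w\|_{-1,p}=\|\psi\|_p,\qquad |w|_{j,p}=\|w\|_p+\mu_j\|w\|_{-1,p}.
\]
Every matrix field $M$ satisfies
\begin{equation}\label{cz}
\|\PP\diver M\|_{-1,p}=\|\Delta^{-1}\curl\diver M\|_p\le Cp\|M\|_p .
\end{equation}

\begin{prop}\label{p:lin}
Let $m\le j\le q$, $s\in I_j$, $t\in I_q$, $s\le t$, and $p=\sqrt{\log q}$. Then
\[
\|S(t,s)w\|_p\le E_q^C\,\frac{\lambda_q}{\lambda_j}\,|w|_{j,p}.
\]
\end{prop}

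\begin{proof}
\emph{Step 1: a rough bound.} Equation \eqref{lin} can be written in each of the forms
\begin{align}
\partial_tw+u\cdot\nabla w&=-w\cdot\nabla u+2\nabla\Delta^{-1}\diver(w\cdot\nabla u),\label{f1}\\
\partial_t\zeta+u\cdot\nabla\zeta&=-w\cdot\nabla\Omega=-\curl(\psi\nabla\Omega),\label{f2}\\
\partial_t\psi+u\cdot\nabla\psi&=2\Delta^{-1}\partial_k\partial_l(\psi\,\partial_ku_l).\label{f3}
\end{align}
Here repeated indices are summed, and \eqref{f3} follows from \eqref{f2} and the identity
\[
\Delta(u\cdot\nabla\psi)-2\partial_k\partial_l(\psi\,\partial_ku_l)=u\cdot\nabla\zeta-\Delta u\cdot\nabla\psi=u\cdot\nabla\zeta+w\cdot\nabla\Omega .
\]
By \eqref{f1} and \eqref{f3}, for each of the norms $\|\cdot\|_p$ and $\|\cdot\|_{-1,p}$ and all $s'\le t'<1$,
\begin{equation}\label{rough}
\|S(t',s')\|\le\exp\Big(Cp\int_{s'}^{t'}\|\nabla u\|_\infty\Big).
\end{equation}

\emph{Step 2: single pulses.} Fix a stage $i$, and let $\mathcal G$ and $\mathcal H$ be the solution operators across its first two pulses. During a pulse, \eqref{lin} is a time change of an autonomous equation whose generator is linear in the profile. The operator across the third pulse is therefore $\mathcal G^{-1}$. By \eqref{rough}, in both norms, $\|\mathcal G^{\pm1}\|\le e^{Cpi}$ and $\|\mathcal H\|\le e^{Cp}$. Integrating \eqref{lin} over the second pulse and using \eqref{cz}, \eqref{rough} and $|H_i|\le2/\kappa_i$, we get
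\begin{equation}\label{H}
\|\mathcal Hw-w\|_{-1,p}\le e^{Cp}\kappa_i^{-1}\|w\|_p .
\end{equation}
We claim that
\begin{equation}\label{G}
\|\mathcal G^{\pm1}w\|_p\le Cpi\,\|w\|_p+e^{Cpi}\ell_i\|w\|_{-1,p}.
\end{equation}
To see this, solve
\[
\partial_ta+u\cdot\nabla a+a_l\nabla u_l=-\psi\nabla\Omega
\]
during the pulse, with initial value $w$. The curl of this equation is \eqref{f2}. Thus $\curl a=\zeta$, and $\|w(t)\|_p\le Cp\|a(t)\|_p$ throughout the pulse. Along trajectories of $u$ the homogeneous system reads $\dot a_1=-a_2\partial_1u_2$, $\dot a_2=0$, so its fundamental matrix has norm at most $1+i$. Moreover $\int\|\nabla\Omega\|_\infty\,dt=\|g_i''\|_\infty\le Ci^3\ell_i$, and $\|\psi\|_p$ grows at most by the factor $e^{Cpi}$. Duhamel's formula gives \eqref{G}.

\emph{Step 3: one stage.} Let
\[
S_i=S(t_{i+1},t_i)=\mathcal G^{-1}\mathcal H\mathcal G=\mathrm{Id}+\mathcal G^{-1}(\mathcal H-\mathrm{Id})\mathcal G .
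\]
Apply \eqref{G} twice to the first expression, and \eqref{H} to the second. This gives
\[
\|S_iw\|_p\le e^{Cp}i^2\|w\|_p+e^{Cpi}\ell_i\|w\|_{-1,p},\qquad
\|S_iw\|_{-1,p}\le\|w\|_{-1,p}+e^{Cpi}\kappa_i^{-1}\|w\|_p .
\]
We have $\mu_{i+1}\le i^2\mu_i$, $\ell_i\le2\mu_i/L_i$ and $\mu_i\le\kappa_i/L_i$. Hence, for an absolute constant $C_0$,
\[
|S_iw|_{i+1,p}\le i^2\big(e^{C_0p}+e^{C_0pi}L_i^{-1}\big)|w|_{i,p}.
\]

\emph{Step 4: iteration.} If $i\ge\sqrt q$, then $\log L_i\ge i(p^2/2)^{2/3}\ge C_0pi$ because $m$ is large, so the bracket is at most $2e^{C_0p}$. There are at most $\sqrt q$ smaller indices, and for each of them the bracket is at most $2e^{C_0p\sqrt q}$. The product of the brackets over $j<i<q$ is thus at most $e^{Cpq}=E_q^C$. The product of the factors $i^2$ is at most $\lambda_q/\lambda_j$. By \eqref{rough} and \eqref{ub}, the incomplete stages $j$ and $q$, together with the passage from $|\cdot|_{j,p}$ to $|\cdot|_{j+1,p}$, cost another factor $E_q^C$.
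\end{proof}

\section{Solution of the forced $3d$ Navier--Stokes equations}\label{s:NS}

Let $v_\nu=(u_\nu,\vt_\nu)$ be the smooth solution of \eqref{2d}--\eqref{ad} on $[0,1)$. By \eqref{fb} and the energy equality, it extends by weak continuity to a Leray solution on $[0,1]$. It is bounded on $[0,t]$ for each $t<1$, so it is the only Leray solution. From now on
\[
w=u_\nu-u,\qquad \zeta=\curl w .
\]
Note that $u_\nu=w=0$ up to time $t_m+T_m$. Define
\[
N=N(\nu)=\min\{q\ge m:\ \nu\lambda_q^2T_q\ge q\},\qquad \nu_0=m/(\lambda_m^2T_m).
\]
By \eqref{T}, $N$ is finite, and clearly $N\to\infty$ as $\nu\to0$. If $\nu<\nu_0$, then $N>m$, and the minimality of $N$ gives
\begin{equation}\label{N}
\nu\lambda_q^2T_q\le q^5\qquad\text{for } m\le q\le N .
\end{equation}

\subsection{Stability up to the diffusive scale}

\begin{lemma}\label{l:grad}
Let $s\in I_j$, $t\in I_q$ and $s\le t$. Assume that $\int_{I_i\cap[0,t]}\|\nabla w\|_\infty\le1/i$ for all $i$. Then every smooth solution of $\partial_t\rho+u_\nu\cdot\nabla\rho=\nu\Delta\rho$ satisfies
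\[
\|\nabla\rho(t)\|_\infty\le C^q\frac{\lambda_q}{\lambda_j}\|\nabla\rho(s)\|_\infty .
\]
\end{lemma}

\begin{proof}
Differentiate the equation and apply the maximum principle. A pause or a pulse $H_i$ increases $\|\nabla\rho\|_\infty$ at most by a factor $C$. During a pulse $\pm G_i$ the only nonzero entry of $\nabla u$ is $\partial_1u_2$. Hence $Y=\|\partial_1\rho\|_\infty+i\|\partial_2\rho\|_\infty$ obeys
\[
Y'\le\big(i^{-1}\|\nabla u\|_\infty+Ci\|\nabla w\|_\infty\big)Y,
\]
and such a pulse costs a factor $Ci$. Stage $i$, or any part of it, thus costs at most $Ci^2$.
\end{proof}

\begin{prop}\label{p:stab}
Let $\nu<\nu_0$ and $m\le q\le N$. On $I_q$ we have
\begin{equation}\label{boot}
\|w\|_\infty\le\nu\lambda_qL_q,\qquad \|\nabla w\|_\infty\le\nu\lambda_q^2L_q^{-2},\qquad \|\nabla\zeta\|_\infty\le\nu\lambda_q^3L_q^{-3}.
\end{equation}
In particular, $\int_{I_q}\|\nabla w\|_\infty\le2q^5L_q^{-2}\le L_q^{-1}$.
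\end{prop}

\begin{proof}
The right-hand sides increase with $q$, and $w(t_m)=0$. By continuity it suffices to assume \eqref{boot} up to a time $t\in I_q$, $q\le N$, and to improve the three bounds at time $t$ by a factor $2$. All time integrals below are restricted to $[0,t]$. By \eqref{N}, Lemma \ref{l:grad} applies.

The field $w$ solves \eqref{lin} with the right-hand side
\[
\mathcal R=\nu\nabla^\perp\Omega+\nu\nabla^\perp\zeta-\PP\diver(w\otimes w).
\]
Let $p=\sqrt{\log q}$. By \eqref{cz},
\[
|\mathcal R|_{j,p}\le\nu\big(\|\nabla\Omega\|_\infty+\mu_j\|\Omega\|_\infty\big)+\nu\big(\|\nabla\zeta\|_\infty+\mu_j\|\zeta\|_\infty\big)+Cp\|w\|_\infty\big(\|\nabla w\|_\infty+\mu_j\|w\|_\infty\big).
\]
Using \eqref{ub}, \eqref{N} and \eqref{boot} for the three terms, we find for $j\le q$ that
\[
\int_{I_j}|\mathcal R|_{j,p}\le j^C\nu\lambda_j\big(L_j^{-4}+L_j^{-3}+pL_j^{-1}\big)\le p\,\nu\lambda_j .
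\]
Duhamel's formula and Proposition \ref{p:lin} give $\|w(t)\|_p\le E_q^C\nu\lambda_q$. We average over balls of radius $1/\lambda_q$ and use $\lambda_q^{2/p}\le E_q^4$ to obtain
\[
\|w(t)\|_\infty\le C\lambda_q^{2/p}\|w(t)\|_p+C\lambda_q^{-1}\|\nabla w(t)\|_\infty\le E_q^C\nu\lambda_q\le\tfrac12\nu\lambda_qL_q .
\]

Next, since $u\cdot\nabla\Omega=0$,
\[
\partial_t\zeta+u_\nu\cdot\nabla\zeta-\nu\Delta\zeta=\Sigma:=\nu\Delta\Omega-w\cdot\nabla\Omega .
\]
By \eqref{ub} and \eqref{boot},
\begin{align*}
\int_{I_j}\|\Sigma\|_\infty&\le j^C\nu(\kappa_j^2+\lambda_jL_j\kappa_j)\le j^C\nu\lambda_j^2L_j^{-3},\\
\int_{I_j}\|\nabla\Sigma\|_\infty&\le j^C\nu(\kappa_j^3+\lambda_j^2L_j^{-2}\kappa_j+\lambda_jL_j\kappa_j^2)\le j^C\nu\lambda_j^3L_j^{-6}.
\end{align*}
The maximum principle, and Duhamel's formula combined with Lemma \ref{l:grad}, yield
\[
\|\zeta(t)\|_\infty\le q^C\nu\lambda_q^2L_q^{-3},\qquad \|\nabla\zeta(t)\|_\infty\le C^q\nu\lambda_q^3L_q^{-6}.
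\]
This improves the third bound. Finally, splitting the Biot--Savart integral at distance $1/\lambda_q$ gives
\[
\|\nabla w(t)\|_\infty\le C\log\lambda_q\,\|\zeta(t)\|_\infty+C\lambda_q^{-1}\|\nabla\zeta(t)\|_\infty\le q^C\nu\lambda_q^2L_q^{-3},
\]
which improves the second.
\end{proof}

\subsection{An approximate eigenfunction}
Let $\nu<\nu_0$. On $[t_m,t_{N+1}]$ define $\tilde u=w$ during the pauses and $\tilde u=u$ during the pulses. Let $\phi$ solve
\[
\partial_t\phi+\tilde u\cdot\nabla\phi=0\quad\text{on }\R^2,\qquad \phi(t_m,x)=\lambda_mx_2 .
\]
Then $\nabla\phi$ and $\rho:=\sin\phi$ are periodic.

\begin{lemma}\label{l:eig}
Let $m\le q\le N$. On $I_q$ we have $\|\nabla\rho\|_2\le q^C\lambda_q$ and $\|\Delta\rho\|_2\le q^C\lambda_q^2$. On $I_q^0$ we have
\[
\|\Delta\rho+\lambda_q^2\rho\|_2\le Cm^{-1/2}\lambda_q^2 .
\]
\end{lemma}

\begin{proof}
Along a trajectory of $\tilde u$, the vector $k=\nabla\phi$ solves $\dot k=-k_l\nabla\tilde u_l$. Let $M(t,s)$ be the fundamental matrix of this equation. During each pulse, the slope of the profile is constant along the trajectory. Call the trajectory \emph{good} if in every pulse this slope has its maximal modulus ($q$ for $\pm G_q$, and $1$ for $H_q$). The flow preserves measure, so the other trajectories have measure at most $\sum_{q\ge m}3q^{-2}\le C/m$.

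Write $k^{(q)}=k_2$ if $q-m$ is even and $k^{(q)}=k_1$ otherwise, and set
\[
[k]_q=\max\{|k^{(q)}|,\tfrac q4|k^{(q+1)}|\}.
\]
Consider a stage with $q-m$ even. Let $a,c,\tilde a$ be the values of $g_q',h_q',g_q'$ on the trajectory during the three pulses. Then
\[
|a|,|\tilde a|\le q,\qquad |c|\le1,\qquad |\tilde a-a|\le\|g_q''\|_\infty\|h_q\|_\infty\le Cq^3\ell_q/\kappa_q\le1 .
\]
Together the three pulses map $(k_1,k_2)$ to
\[
\big((a\tilde ac+\tilde a-a)k_2+(1-\tilde ac)k_1,\ \ (1+ac)k_2-ck_1\big).
\]
Within the pause $|M-\mathrm{Id}|\le C/L_q$, by Proposition \ref{p:stab}. Therefore, if $[k]_q=1$ and $k'=M(t_{q+1},t_q)k$,
\[
|k_1'-a\tilde ac\,k_2|\le7,\qquad |k_2'|\le q+3 .
\]
For either parity and any vector $k$ we conclude that
\begin{itemize}
\item[(a)] $[k']_{q+1}\le(q^2+7)[k]_q$ on every trajectory;
\item[(b)] if the trajectory is good and $[k]_q=|k^{(q)}|$, then $[k']_{q+1}=|(k')^{(q+1)}|\ge(q^2-7)[k]_q$.
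\end{itemize}
At time $t_m$ we have $\nabla\phi=(0,\lambda_m)$. Iterating (a) and (b), we see that on $I_q^0$ the bound $|\nabla\phi|\le(1+C/m)\lambda_q$ holds everywhere, and $|\nabla\phi|\ge(1-C/m)\lambda_q$ holds on good trajectories. Hence
\begin{equation}\label{eik}
\big\||\nabla\phi|^2-\lambda_q^2\big\|_2\le Cm^{-1/2}\lambda_q^2\ \text{ on }I_q^0,\qquad \|\nabla\phi\|_\infty\le Cq^2\lambda_q\ \text{ on }I_q .
\end{equation}

Property (a) also gives $|M(t,s)|\le j^C\lambda_q/\lambda_j$ for $s\in I_j$, $t\in I_q^0$ and $s\le t$. Differentiating the equation for $\phi$ twice, we find along trajectories
\[
\nabla^2\phi(t)=-\int_{t_m}^tM(t,s)\,\big(\partial_l\phi\,\nabla^2\tilde u_l\big)(s)\,M(t,s)^T\,ds .
\]
Since $\|\nabla^2w\|_2\le C\|\nabla\zeta\|_2$, the bounds \eqref{ub}, \eqref{N} and \eqref{boot} give $\int_{I_j}\|\nabla^2\tilde u\|_2\le j^C\lambda_jL_j^{-3}$. Thus on $I_q^0$
\[
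\|\nabla^2\phi\|_2\le\lambda_q^2\sum_{j\ge m}j^CL_j^{-3}\le\lambda_q^2/m .
\]
On all of $I_q$ the same bound holds with an additional factor $q^C$. The lemma now follows from \eqref{eik} and the identity $\Delta\rho=\Delta\phi\cos\phi-|\nabla\phi|^2\rho$.
\end{proof}

\subsection{Beyond the diffusive scale}
Let $\nu>0$ and $n\ge m$. We split $u_\nu=y+z$, where $z=0$ for $t\le t_n$ and
\[
z(t)=\int_{t_n}^te^{\nu(t-s)\Delta}f(s)\,ds\qquad\text{for } t\ge t_n.
\]
By \eqref{fb},
\begin{equation}\label{z}
\|z\|_\infty\le2U_n,\qquad \|\nabla z\|_\infty\le\lambda_q\ \text{ on }I_q .
\end{equation}
Set $B_q=L_q^{16}\lambda_q^{-2}(\nu T_q)^{-3/2}$. By \eqref{T},
\begin{equation}\label{Bq}
B_{q+1}/B_q\le1/q=(\lambda_q/\lambda_{q+1})^{1/2}.
\end{equation}

\begin{lemma}\label{l:y}
Let $t<1$ and $2\le p<\infty$, and suppose that $|u_\nu|\le X$ at all times in $[t_n,1)\cap[0,t]$. Then
\[
\|\nabla y(t)\|_p\le Cp\,\frac{n}{\tau_n}+Cp^{3/2}B_nX .
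\]
\end{lemma}

\begin{proof}
Let $\xi=\curl y$. For $t\le t_n$, the maximum principle and \eqref{fb} give $\|\xi\|_\infty\le Cn/\tau_n$. For $t>t_n$,
\[
\partial_t\xi+u_\nu\cdot\nabla\xi-\nu\Delta\xi=-\diver(u_\nu\curl z).
\]
Test with $|\xi|^{p-2}\xi$, integrate by parts, and absorb $\nabla\xi$ in the viscous term. The result is
\[
\frac d{dt}\|\xi\|_p^2\le\frac p\nu X^2\|\curl z\|_\infty^2 .
\]
If $V$ is a profile of stage $q$, then $\curl V$ is a mean-zero function of one variable with period at most $2\pi/\ell_q$. Hence $\|e^{\nu s\Delta}\curl V\|_\infty\le Cqe^{-\nu\ell_q^2s}$. The time factor multiplying $V$ in $f$ has $L^2$ norm $C\tau_q^{-3/2}$. By Young's convolution inequality and \eqref{Bq},
\[
\nu^{-1/2}\|\curl z\|_{L^2_tL^\infty_x}\le C\sum_{q\ge n}q\,\ell_q^{-2}(\nu\tau_q)^{-3/2}\le CB_n .
\]
We conclude by $\|\nabla y\|_p\le Cp\|\xi\|_p$.
\end{proof}

In the rest of this section we view functions as periodic on $\R^2$. Integrals over the disc $B(x,d)$ are taken with respect to the usual Lebesgue measure. For $p\ge4$ and $0<d\le1$, Morrey's inequality applied to $y$ gives
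\begin{equation}\label{morrey}
|u_\nu(t,x)|\le Cd^{-1}\|u_\nu(t)\|_{L^2(B(x,d))}+4U_n+Cd^{1-2/p}\|\nabla y(t)\|_p .
\end{equation}

\begin{prop}\label{p:late}
Let $\nu<\nu_0$ and $p=\log\lambda_N$, and let $n$ be the least index with $\lambda_n\ge L_N^{60}\lambda_N$. On $[t_N,1)$ we have
\[
\|u_\nu\|_\infty\le\min\{1,\ L_N^{73}\nu\lambda_N\},\qquad \|\nabla y\|_p\le\lambda_N .
\]
\end{prop}

\begin{proof}
In this proof we drop the index $N$ from $\lambda_N,L_N,T_N,U_N$. We have $1\le\nu\lambda^2T\le N^5$. Together with \eqref{boot} and \eqref{fb}, this gives
\begin{equation}\label{U}
\|u_\nu(t_N)\|_\infty\le U,\qquad \int_{t_N}^1\|f\|_\infty\le2U,\qquad \nu\le TU^2 .
\end{equation}
Fix $t'\in(t_N,1)$, and let $X$ be the maximum of $|u_\nu|$ on $[t_N,t']\times\T^2$.

\emph{Step 1: the gradient of $y$.} We have $N<n\le2N$ and $\lambda_n\le4N^2L^{60}\lambda$. Since $1/(\lambda_q\tau_q)$ decreases, $1/\tau_n\le4N^2L^{62}/T$. By \eqref{Bq}, $B_n\le L^{-30}B_N\le L^{-14}\lambda$. Lemma \ref{l:y} therefore gives
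\begin{equation}\label{y}
\|\nabla y\|_p\le L^{63}/T+L^{-13}\lambda X\qquad\text{on }[t_N,t'].
\end{equation}

\emph{Step 2: local energy.} Assume $X\ge U$. Put $R=TX$ and
\[
\mathcal E(t)=\sup_{x}R^{-1}\|u_\nu(t)\|_{L^2(B(x,R))}.
\]
We claim that $\mathcal E\le CU$ on $[t_N,t']$. Up to a constant, $P_\nu$ is a sum of second order Riesz transforms of the entries of $u_\nu\otimes u_\nu$. The part of $u_\nu\otimes u_\nu$ in $B(x,4R)$ contributes at most $CXR\,\mathcal E$ to the $L^2$ norm of $P_\nu$. The contribution of the remaining part has oscillation on $B(x,2R)$ at most
\[
CR\int_{|x'-x|>4R}\frac{|u_\nu(x')|^2}{|x'-x|^3}\,dx'\le C\mathcal E^2\le CX\mathcal E .
\]
Thus $\|P_\nu-c\|_{L^2(B(x,2R))}\le CXR\,\mathcal E$ for a suitable $c=c(t,x)$. Let $\varphi$ be a standard cutoff, equal to $1$ on $B(x,R)$ and supported in $B(x,2R)$. Then
\[
\frac d{dt}\int\varphi|u_\nu|^2\le\int|u_\nu|^2(\nu\Delta\varphi+u_\nu\cdot\nabla\varphi)+2\int(P_\nu-c)\,u_\nu\cdot\nabla\varphi+2\int\varphi f\cdot u_\nu .
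\]
By \eqref{U}, $X/R+\nu/R^2\le2/T$. Integrating in time and taking the supremum in $x$, we get
\[
\mathcal E(t)^2\le CU^2+CU\sup_{[t_N,t']}\mathcal E+\frac CT\int_{t_N}^t\mathcal E^2 .
\]
Since $1-t_N\le4T$, Gr\"onwall's inequality proves the claim.

\emph{Step 3: conclusion.} Let $C_1$ be a large absolute constant, and suppose that $X\ge C_1U$. Take $d=C_1UT=C_1L^9/\lambda$. Then $d\le\min\{R,1\}$ and $d^{-2/p}\le e^2$. By \eqref{morrey}, Step 2 and \eqref{y},
\[
X\le CX/C_1+CC_1\big(L^{63}U+L^{-4}X\big).
\]
Choosing first $C_1$ and then $m$ large, we obtain $X\le L^{64}U$. This also holds if $X<C_1U$. Hence $X\le L^{73}/(\lambda T)\le\min\{1,L^{73}\nu\lambda\}$, independently of $t'$. Inserting $X\le1$ in \eqref{y} gives the second assertion.
\end{proof}

\section{Proof of Theorem \ref{A}}

Existence, uniqueness and smoothness for $t<1$ were established at the start of Section \ref{s:NS}.

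\medskip\noindent{\bf Proof of (i).}
By \eqref{fb}, $\|f\|_{L^1_tL^\infty_x}\le2U_m\le\varepsilon$ for $m$ large. As $q\to\infty$, both $\ell_q$ and $\kappa_q$ equal $\lambda_q^{1+o(1)}$, and both $T_q$ and $\tau_q$ equal $\lambda_q^{-\gamma+o(1)}$. By interpolation,
\[
\|f\|_{L^r(I_q;C^\sigma)}\le Cq\,\tau_q^{1/r-2}\ell_q^{\sigma-1}=\lambda_q^{\sigma-1+2\gamma-\gamma/r+o(1)},
\]
which is summable in the stated range. If $\gamma=0$, the smooth function $f\mathbf 1_{I_q}$ is bounded by $\lambda_q^{-1+o(1)}$, and its space-time gradient by $\lambda_q^{o(1)}$. Its norms in $C^\sigma([0,1]\times\T^2)$ are therefore summable for every $\sigma<1$.

\medskip\noindent{\bf Proof of (ii).}
By the energy equality for \eqref{ad}, it suffices to find a time $t<1$ with $\|\vt_\nu(t)\|_2\le Cm^{-1/2}$, and then to take $m$ large. Up to time $t_m+T_m$ we have $\vt_\nu=e^{-\nu\lambda_m^2t}\vt_{\rm in}$. If $\nu\ge\nu_0$, this gives $\|\vt_\nu(t_m+T_m)\|_2\le e^{-m}$.

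Let $\nu<\nu_0$, and let $\rho$ be as in Lemma \ref{l:eig}. Define a continuous function $A$ by $A(t_m)=\nu\lambda_m^2t_m$, with $A'=\nu\lambda_q^2$ on $I_q^0$ and $A'=0$ during the pulses. The function $\Theta=e^{-A}\rho$ agrees with $\vt_\nu$ at time $t_m$, and
\[
(\partial_t+u_\nu\cdot\nabla-\nu\Delta)\Theta=
\begin{cases}
-\nu e^{-A}(\Delta\rho+\lambda_q^2\rho)&\text{on }I_q^0,\\
e^{-A}(w\cdot\nabla\rho-\nu\Delta\rho)&\text{on }I_q\setminus I_q^0 .
\end{cases}
\]
By Lemma \ref{l:eig}, the $L^2$ norm of the first expression is at most $Cm^{-1/2}A'e^{-A}$. Its integral over all the pauses is therefore at most $Cm^{-1/2}$. By Lemma \ref{l:eig}, \eqref{boot} and \eqref{N}, the time integral of the $L^2$ norm of the second expression is at most $q^C\tau_q\nu\lambda_q^2L_q\le q^CL_q^{-1}$. Since the evolution \eqref{ad} is a contraction in $L^2$ and $A(t_{N+1})\ge N$,
\[
\|\vt_\nu(t_{N+1})\|_2\le e^{-N}+Cm^{-1/2}+\sum_{q\ge m}q^CL_q^{-1}\le Cm^{-1/2}.
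\]

\medskip\noindent{\bf Proof of (iii).}
We first observe that if $|u_\nu|\le X$ on $[s_0,1)$, then
\begin{equation}\label{par}
\|\nabla\vt_\nu(t)\|_\infty\le C\big(\|\nabla\vt_\nu(s_0)\|_\infty+X/\nu\big)\qquad\text{for } s_0\le t<1 .
\end{equation}
Indeed, apply Duhamel's formula for the heat equation from time $\max\{s_0,t-c\nu/X^2\}$. Since $|\vt_\nu|\le1$, the free term has gradient at most $\|\nabla\vt_\nu(s_0)\|_\infty+Cc^{-1/2}X/\nu$. The drift term has gradient at most $C\sqrt c\,\sup_{[s_0,t]}\|\nabla\vt_\nu\|_\infty$, which is absorbed when $c$ is small.

Fix $\alpha\in(0,1)$. Choose $\nu_1\in(0,\nu_0)$ such that $1-2/\log\lambda_N\ge\alpha$ for all $\nu<\nu_1$. We claim that, for such $\nu$,
\begin{equation}\label{hol}
\|v_\nu\|_\infty\le C,\qquad \|v_\nu\|_{C^\alpha}\le L_q^C\lambda_q^\alpha\qquad\text{on }I_q,\ \text{for all }q\ge m .
\end{equation}
If $q\le N$, then \eqref{fb}, \eqref{N} and \eqref{boot} give $\|u_\nu\|_\infty\le2U_q$ and $\|\nabla u_\nu\|_\infty\le2\lambda_q$. Lemma \ref{l:grad} gives $\|\nabla\vt_\nu\|_\infty\le C^q\lambda_q$, and \eqref{hol} follows by interpolation.

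If $q>N$, then Proposition \ref{p:late} and \eqref{par} give $|u_\nu|\le1$ and $\|\nabla\vt_\nu\|_\infty\le L_N^C\lambda_N$. With $n$ and $p$ as in that proposition, \eqref{z} gives $\|z\|_{C^\alpha}\le C\lambda_q^\alpha$. Also $|y|\le C$, and $\|y\|_{C^{1-2/p}}\le C\lambda_N$ by Morrey's inequality. Hence $\|y\|_{C^\alpha}\le C\lambda_N^{\alpha/(1-2/p)}\le C\lambda_N^\alpha$. This proves \eqref{hol}.

On $[0,t_m]$ the solution is explicit and uniformly Lipschitz. By \eqref{hol}, if $\alpha r<\gamma$,
\[
\int_{t_m}^1\|v_\nu\|_{C^\alpha}^r\,dt\le2\sum_{q\ge m}T_qL_q^{Cr}\lambda_q^{\alpha r}=\sum_{q\ge m}\lambda_q^{\alpha r-\gamma+o(1)}<\infty ,
\]
and the sum does not depend on $\nu<\nu_1$.

It remains to treat $\nu\ge\nu_1$. Take $n=m$, and fix $p\ge4$ with $1-2/p\ge\alpha$. Let $X$ be the maximum of $|u_\nu|$ up to a time $t'<1$. Lemma \ref{l:y} gives $\|\nabla y\|_p\le C'(1+X)$, where $C'$ depends only on $m$, $p$ and $\nu_1$. The energy estimate gives $\|u_\nu\|_2\le2U_m$. Choosing $d$ small in \eqref{morrey}, we bound $X$, and hence $\|\nabla y\|_p$, independently of $t'$ and $\nu\ge\nu_1$. By \eqref{z} and \eqref{par}, the estimates \eqref{hol} hold again, up to a factor independent of $\nu$ and $q$. We conclude as before.

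\medskip\noindent{\bf Proof of (iv).}
Let $\vt_0$ be the solution of the transport equation with velocity $u$ and datum $\vt_{\rm in}$. Then $v_0=(u,\vt_0)$ is bounded, is smooth for $t<1$, and solves \eqref{E} with $P_0=0$. Fix $t<1$. Since $N\to\infty$, \eqref{boot} shows that $w\to0$ uniformly on $[0,t]$. Consequently
\[
\sup_{[0,t]}\|\vt_\nu-\vt_0\|_2\le\int_0^t\big(\|w\|_\infty\|\nabla\vt_0\|_2+\nu\|\Delta\vt_0\|_2\big)\,ds\to0 .
\]
Together with the uniform $L^\infty$ bound, this gives convergence in $L^2((0,1)\times\T^3)$. \qed

\section{Proof of Theorem \ref{B}}

This section is independent of the stability theory above. As in the passive scalar constructions of \cite{CCS,HT}, we nest shears so that the outcome depends on the parity of the number of scales that the viscosity resolves. The frequencies and the viscosities are chosen in turn, in the spirit of \cite{HT}.

\medskip\noindent{\bf The force.}
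Let $\delta_n=2^{-n-3}$. Let $\Lambda$ be the periodic function equal to $2|s|-\pi$ on $[-\pi,\pi]$, and let $\Pi(s)=\pi\operatorname{sign}(\sin s)$. The values of $\Lambda$ are uniformly distributed on $[-\pi,\pi]$. Let $\Lambda_n$ and $\Pi_n$ be mollifications that agree with $\Lambda$ and $\Pi$ outside a set of measure $\delta_n^2$. They have mean zero, and $\Lambda_n(s\pm\pi)=-\Lambda_n(s)$. Given integers $K_0=1$ and $K_n\ge8^n$, define
\begin{align*}
V_n&=K_{n-1}^{-1}\big(\Lambda_n(K_nx_2),0\big),& V_n'&=V_n&&\text{for $n$ odd},\\
V_n&=K_{n-1}^{-1}\big(0,\Lambda_n(K_nx_1)\big),& V_n'&=-V_n+K_{n-1}^{-1}\big(0,\Pi_n(K_nx_1)\big)&&\text{for $n$ even}.
\end{align*}
Block $n\ge1$ consists of the pulse with profile $V_n$ on $[1-2^{1-n},1-2^{-n}]$ and the pulse with profile $V'_n$ on $[1+2^{-n},1+2^{1-n}]$. Let $u^n$ be the sum of the first $n$ blocks, let $u=\lim_nu^n$, and let $f=\partial_tu$. The time derivative of block $n$ has sup norm at most $C4^n/K_{n-1}\le C2^{-n}$, and its norm in $L^2_tH^{-1}_x$ is at most $C/K_n$. In particular $f$ is continuous, and it is smooth for $t\ne1$. For each $\nu>0$ the solution of \eqref{2d}--\eqref{ad} is bounded, so it is the unique Leray solution.

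Let $\vt^n$ be the solution of the transport equation with velocity $u^n$ and datum $\sin x_1$, and let $\beta_n=\vt^n(1)$. Thus $\beta_0=\sin x_1$ and $\beta_n(x)=\beta_{n-1}(x-V_n(x))$. We choose the $K_n$ inductively. Each must satisfy finitely many lower bounds, which depend only on earlier choices. The first of these is
\begin{equation}\label{K}
\pi\|\nabla\beta_{n-1}\|_\infty\le\delta_nK_n .
\end{equation}

\medskip\noindent{\bf Even truncations.}
Let $n$ be odd, and consider the flow of $u^{n+1}$ across $[1-2^{1-n},1+2^{1-n}]$. Outside a set of measure $\delta_{n+1}^2$, block $n+1$ shifts $x_2$ by $\pm\pi/K_n$. The two pulses of block $n$ then cancel, and this shift is the total displacement. By \eqref{K},
\[
\|\vt^{n+1}(t)-\vt^{n-1}(t)\|_2\le2\delta_{n+1}+\delta_n\qquad\text{for } t\ge1+2^{1-n},
\]
while the two functions coincide for $t\le1-2^{1-n}$. Hence $\vt^{2k}(t)$ converges strongly in $L^2$ for each $t\neq1$. The limit satisfies $\|\vt^{\rm cs}(t)\|_2^2=1/2$.

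\medskip\noindent{\bf Odd truncations.}
Let $A_n$ denote averaging over translations by $s\in[-\pi/K_n,\pi/K_n]$, in $x_1$ if $n$ is even and in $x_2$ if $n$ is odd. Then $A_0\beta_0=0$. For odd $n$,
\[
A_n\beta_n(x)=\frac1{2\pi}\int_{-\pi}^\pi\beta_{n-1}\Big(x_1-\frac{\Lambda_n(K_nx_2+s)}{K_{n-1}},\ x_2+\frac s{K_n}\Big)\,ds .
\]
By \eqref{K} and the uniform distribution of $\Lambda$, this differs from $A_{n-1}\beta_{n-1}(x)$ by at most $\delta_n+2\delta_n^2\le2\delta_n$. The same holds for even $n$, with the coordinates exchanged. Thus $|A_n\beta_n|\le2\sum_{j=1}^n\delta_j$.

For odd $n$ we have $\vt^n(1+2^{1-n},x)=\beta_{n-1}(x-2V_n(x))$. As $K_n\to\infty$, this converges weakly to
\[
\frac1{2\pi}\int_{-\pi}^\pi\beta_{n-1}\big(x_1-2\Lambda_n(s)/K_{n-1},\,x_2\big)\,ds .
\]
Up to an error $2\delta_n^2$, this function is the mean of two translates of $A_{n-1}\beta_{n-1}$. Its modulus is therefore at most $2\sum_{j\ge1}\delta_j=1/4$. The subsequent flow is smooth and independent of $K_n$. So we can take $K_n$ so large that $\vt^n$ is within $\delta_n$, in $L^2((1+2^{1-n},2);H^{-1})$, of a function bounded by $1/4$.

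Let $\vt^{\rm ds}$ be a weak$^*$ limit point of the sequence $\vt^{2k+1}$. Then $|\vt^{\rm ds}|\le1/4$ for $t>1$, and $\vt^{\rm ds}=\vt^{\rm cs}$ for $t<1$. Since $u^n\to u$ and $\partial_tu^n\to f$ uniformly, both $v_0^{\rm cs}=(u,\vt^{\rm cs})$ and $v_0^{\rm ds}=(u,\vt^{\rm ds})$ solve \eqref{E}. Their energy properties follow from $\|u(t)\|_2^2=2\int_0^t\int f\cdot u$ and $\|v_{\rm in}\|_2^2=1/2$.

\medskip\noindent{\bf The viscosities.}
We measure pairs $(u,\vt)$ in the norm $\|u\|_{L^\infty_{t,x}}+\|\vt\|_{L^\infty_tL^2_x}$. Once $K_1,\dots,K_n$ are fixed, $(u^n,\vt^n)$ is a smooth solution of the forced Euler equations. By the classical inviscid limit, there is $\nu_n\le1/n$ such that the solution of \eqref{2d}--\eqref{ad} with viscosity $\nu_n$ and force $\partial_tu^n$ is within $\delta_n$ of $(u^n,\vt^n)$.

At the fixed viscosity $\nu_n$, and among forces with a common $L^\infty$ bound, the solution depends continuously on the force in the norm of $L^2_tH^{-1}_x$. Indeed, the energy estimate for the difference of two solutions gives continuity in $L^\infty_tL^2_x$, and the $C^{1/2}_x$ bound upgrades this to uniform convergence of the planar velocity. So there is $\eta_n>0$ such that a change of force of size at most $\eta_n$ moves the solution by at most $\delta_n$.

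For each $j>n$ we require $K_j$ to be so large that the force of block $j$ has norm at most $2^{-j}\eta_n$ in $L^2_tH^{-1}_x$. Then the solution $v_{\nu_n}$ with the full force $f$ is within $2\delta_n$ of $(u^n,\vt^n)$. It follows that $v_{\nu_n}$ converges weakly$^*$ in $L^\infty$ to $v_0^{\rm cs}$ along the even indices, and to $v_0^{\rm ds}$ along a subsequence of the odd ones. \qed

\begin{thebibliography}{BCCDS}

\bibitem[ACM]{ACM} D. Albritton, M. Colombo, G. Mescolini, \emph{Vanishing viscosity non-unique solutions to the forced 2D Euler equations}, arXiv:2507.19257.

\bibitem[BCCDS]{BCCDS} E. Bru\`e, M. Colombo, G. Crippa, C. De Lellis, M. Sorella, \emph{Onsager critical solutions of the forced Navier--Stokes equations}, arXiv:2212.08413.

\bibitem[BDL]{BDL} E. Bru\`e, C. De Lellis, \emph{Anomalous dissipation for the forced 3D Navier--Stokes equations}, Comm. Math. Phys. 400 (2023), 1507--1533.

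\bibitem[Ch]{Ch} A. Cheskidov, \emph{Dissipation anomaly and anomalous dissipation in incompressible fluid flows}, preprint, 2023.

\bibitem[CP]{CP} A. Cheskidov, Q. Peng, \emph{Anomalous dissipation at Onsager-critical regularity}, arXiv:2512.24568.

\bibitem[CCS]{CCS} M. Colombo, G. Crippa, M. Sorella, \emph{Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence}, Ann. PDE 9 (2023).

\bibitem[CET]{CET} P. Constantin, W. E, E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994), 207--209.

\bibitem[DEIJ]{DEIJ} T. D. Drivas, T. M. Elgindi, G. Iyer, I.-J. Jeong, \emph{Anomalous dissipation in passive scalar transport}, Arch. Ration. Mech. Anal. 243 (2022).

\bibitem[EL]{EL} T. M. Elgindi, K. Liss, \emph{Norm growth, non-uniqueness, and anomalous dissipation in passive scalars}, Arch. Ration. Mech. Anal. 248 (2024).

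\bibitem[HT]{HT} L. Huysmans, E. S. Titi, \emph{Non-uniqueness and inadmissibility of the vanishing viscosity limit of the passive scalar transport equation}, preprint, 2023.

\bibitem[JY]{JY} I.-J. Jeong, T. Yoneda, \emph{Vortex stretching and anomalous dissipation for the incompressible 3D Navier--Stokes equations}, arXiv:2001.02333.

\bibitem[JS]{JS} C. J. P. Johansson, M. Sorella, \emph{Anomalous dissipation via spontaneous stochasticity with a two-dimensional autonomous velocity field}, arXiv:2409.03599.

\bibitem[Li]{Li} C. Li, \emph{An annular spiral construction for anomalous dissipation in the forced Navier--Stokes equations}, arXiv:2611.29458.

\bibitem[Se]{Se} J. Serrin, \emph{The initial value problem for the Navier--Stokes equations}, in: Nonlinear Problems, Univ. of Wisconsin Press, 1963, 69--98.

\bibitem[St]{St} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton Univ. Press, 1970.

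\bibitem[Z]{Z} S. Zelik, \emph{Infinite energy solutions for damped Navier--Stokes equations in $\R^2$}, J. Math. Fluid Mech. 15 (2013), 717--745.

\end{thebibliography}

\end{document}
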